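\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{Vanishing theorem for the Bloch--Kato Selmer groups of abelian varieties at $s=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
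\maketitle

\textbf{Abstract.} The finiteness of $K_2$ of a ring of integers forces a family of Selmer groups to be finite and almost always zero. We prove an analogue one dimension higher. For any abelian variety $A$ over any number field, the Bloch--Kato Selmer group of $H^1(\overline A,\QZ)$ is finite for every $\ell$, and it is zero for all primes $\ell\le x$ with $O(x^\varepsilon)$ exceptions. The proof constructs elements of $K_2$ of a curve with prescribed boundary in the localization sequence and with controlled denominators. A byproduct is the dimension formula predicted by Bloch and Kato for $h^1(A)(2)$. We apply it to show that, for arithmetic surfaces, finite generation of $K_2$ implies the upper bound in Beilinson's rank conjecture.

\tableofcontents

\section{Introduction}

Let $k$ be a number field, $V$ an $\ell$-adic representation of its Galois group, and $W$ the quotient of $V$ by a stable lattice. Bloch and Kato \cite{BK} define subspaces $H^1_f(k_v,V)$ of the local cohomology groups. The Selmer group $H^1_f(k,W)$ consists of the classes which lie in the image of $H^1_f(k_v,V)$ at every place $v$.

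The basic example comes from algebraic K-theory. Quillen's localization sequence identifies $K_2(\mathcal O_k)$ with the kernel of the tame symbols, and Garland \cite{Ga1} showed that this kernel is finite. Tate's comparison with Galois cohomology \cite{Tat} and global duality then give the following.

\begin{thm}\label{classical}
The group $H^1_f(k,\QZ(-1))$ is finite for every prime $\ell$, and it is zero for all large $\ell$.
\end{thm}

Now let $\X$ be a regular proper model of a curve $C$ of genus $g$ over $k$. Its higher arithmetic K-groups, in the sense of Deligne and Soul\'e, sit in an exact sequence
\begin{equation}\label{khat}
\widehat K_2(\X)\to K_2(\X)\to H^2_{\mathcal D}(\X,\R(2))\to\widehat K_1(\X)\to K_1(\X).
\end{equation}
Tang \cite{Tan} proved a localization theorem for such groups. Their size remains unknown, because it depends on the regulator in the middle of (\ref{khat}). Beilinson \cite{Be} conjectures that $K_2(\X)$ is, up to torsion, a lattice in the target, which has dimension $g[k:\Q]$. In the $\ell$-adic form of the conjecture the target is $H^1_f(k,H^1(\overline C,\Q_\ell(2)))$. This space has the expected dimension exactly when the Selmer group of $H^1(\overline C,\QZ)$ is finite, and the order of that group enters the conjectural formula of \cite{BK} for $L(C,2)$.

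Our main result is an analogue of Theorem~\ref{classical} for these groups.

\begin{thm}\label{main}
Let $A$ be an abelian variety over a number field $k$, and put
$$\mathrm{Sel}_\ell(A)=H^1_f\big(k,H^1(\overline A,\QZ)\big).$$

(i). The group $\mathrm{Sel}_\ell(A)$ is finite for every prime $\ell$.

(ii). For every $\varepsilon>0$, the number of primes $\ell\le x$ with $\mathrm{Sel}_\ell(A)\ne0$ is $O_{A,\varepsilon}(x^\varepsilon)$.
\end{thm}

There is no hypothesis of modularity, of complex multiplication or on the reduction of $A$. By Flach's duality \cite{Fl1}, part (ii) says that the Bloch--Kato Tate--Shafarevich group of $h^1(A)(2)$ has no $\ell$-torsion outside a very sparse set of primes. That set is conjectured to be finite. We do not prove this, nor do we relate the order of the group to $L(A,2)$.

The obstacle is that a general abelian variety carries no known Euler system. We replace it by elements of $K_2$ of the function field of a curve whose tame symbols are prescribed up to a multiple $D$. Each element depends on an auxiliary prime $p$, and we prove that $D\le\exp(p^\varepsilon)$ (Theorem~\ref{torsion}). A non-zero Selmer class forces $\ell$ to divide $D$ for a positive proportion of the auxiliary primes up to a fixed power of $\ell$. Since $D$ does not depend on $\ell$, this can happen only for few $\ell$. The elements are combinations of symbols whose two divisors meet, on the arithmetic surface, almost only at points of small norm. A spectral gap shows that the required combination exists.

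The dimension formula of Bloch and Kato follows from part (i) (Corollary~\ref{rank}). We then return to (\ref{khat}), and prove that $K_2(\X)$ has rank at most $g[k:\Q]$ if it is finitely generated (Theorem~\ref{application}).

Part (i) is the boundary case of the vanishing problems raised by Jannsen \cite{Ja}. Earlier results of this type rest on special elements: see \cite{BK} and \cite{Ki} for elliptic curves with complex multiplication, and \cite{Ka2} for modular forms. Even there, finiteness at a given non-critical twist is obtained only under an extra hypothesis on $\ell$. The closest earlier work for arbitrary curves is due to Bloch \cite{Bl} and Raskind \cite{Ra}. Bloch conjectured that the group $V(C)=\ker(SK_1(C)\to k^\times)$ is torsion, and Raskind proved that $V(C)\otimes\Q/\Z=0$. Theorem~\ref{torsion} is a quantitative form of Bloch's conjecture for particular elements.

Several ideas are borrowed. Annihilating Selmer classes by K-theory classes with prescribed boundary is Flach's method \cite{Fl2}. Relations among smooth values come from the number field sieve \cite{LL}, and vanishing through a spectral gap comes from Garland \cite{Ga2}. The large sieve argument of Section~\ref{sec:primes} follows Duke and Kowalski \cite{DK}. The proof also depends on the zero-free half-plane for Hecke $L$-functions, proved in preprints of 2026 and stated as Theorem~\ref{qrh}.

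Section~\ref{sec:smooth} counts smooth values on an arithmetic surface. Section~\ref{sec:rigid} proves the spectral gap. Section~\ref{sec:torsion} constructs the elements of $K_2$, and Section~\ref{sec:selmer} deduces Theorem~\ref{main}. Section~\ref{sec:app} contains the application.

\section{Smooth values on an arithmetic surface}\label{sec:smooth}

\subsection{Notation}\label{sec:notation}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g\ge1$ over $\Q$, with Jacobian $J$. Fix a morphism $t:C\to\mathbb P^1$ of degree $m\ge5$ with simple branching. Its geometric monodromy group is the symmetric group on $m$ letters. For $s\in\mathbb P^1(\Q)$, let $K_s$ be the algebra of the fibre over $s$.

We choose the coordinate so that $0,1,\infty$ are not branch points, $K_0$ and $K_1$ are fields, and there are geometric points $x_0,x_1$ over $0,1$ such that
$$\delta=[x_0]-[x_1]\quad\text{is killed by no non-zero endomorphism of }J_{\overline\Q}.$$
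This is possible by Hilbert's irreducibility theorem and the specialization theorem \cite{Si}, applied to the sections $x\mapsto\varphi([x_0]-[x])$ for $\varphi\in\mathrm{End}(J_{\overline\Q})$.

Let $\X$ be the normalization of $\mathbb P^1_\Z$ in $\Q(C)$. It is finite and flat over $\mathbb P^1_\Z$, and smooth over $\Z$ outside a finite set $\Sigma$ of primes. Fix a multiple $e\ge6g+9$ of $3$ such that $H^1(\X,\mathcal O(e'))=0$ for $e'\ge e-12$. Put $L=H^0(\X,\mathcal O(e))$, and let $L'\subset L$ consist of the sections vanishing on the fibres over $0$ and $1$. The choice of $e$ ensures that the conditions imposed below along different fibres of $t$ are independent.

We view $h\in L$ as a rational function with poles over $\infty$. We write $Nh\in\Z[t]$ for its norm, $D_h\subset\X$ for the zero scheme of the section, and $K_h$ for the algebra of $D_h\otimes\Q$. For $s=a/T$ in lowest terms, let $D_s=\mathrm{Spec}\,\mathcal O_s\subset\X$ be the closure of the fibre over $s$, and put $h_s=T^eh|_{D_s}\in\mathcal O_s$.

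Let $y$ be a large parameter. Let $\cP$ be the set of points $P\in\X(\F_q)$, for primes $q=q_P$ with $|\log(q/y)|\le1$, at which $t$ is \'etale and $t\ne0,1,\infty$. Put
$$\theta_P=\log(q_P/y),\qquad \omega_P=\frac{\log q_P}{2q_P},\qquad \cP_s=\cP\cap D_s .$$
We regard the points of $\cP_s$ as prime ideals of $K_s$. For an ideal $\mathfrak c$ of $K_s$, set
$$f_n(\mathfrak c)=N\mathfrak c\sum_{P_1\cdots P_n=\mathfrak c}\omega_{P_1}\cdots\omega_{P_n}\qquad(P_i\in\cP_s).$$
Let $G_n$ be the $n$-fold convolution of the uniform probability density on $[-1,1]$. The letter $\eta$ denotes a positive constant which may decrease from line to line.

\subsection{Prime ideals in the fibres}\label{sec:primes}

\begin{thm}\label{qrh}
For every number field, the Dedekind zeta function and the $L$-functions of all Hecke characters of finite order have no zero with real part greater than $31/32$.
\end{thm}
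\begin{proof}
This is due to Cureton and Thorner \cite{CT}, following \cite{OA}. See \cite{Li} for the statement and for further zero-free half-planes over all number fields.
\end{proof}

We also need characters of infinite order, but only for most fibres.

\begin{prop}\label{good}
Let $A\ge1$ and $\kappa>0$, and fix a sufficiently large integer $n$. Let $T$ be a large prime and $T^\kappa\le y\le T$. For all but $O(T^{3/4})$ of the numbers $s=a/T$ with $|s|\le A$, the algebra $K_s$ is a field with the following property.

Let $M\le T^A$ be a positive integer and $\fb$ an ideal of norm at most $T^A$, and put $Z=(y^nN\fb)^{1/m}$. Take a class in $\fb/M\fb$ which generates $\fb$ at the primes dividing $M$. Take a cube in $K_s\otimes\R$ of side at least $ZT^{-A}$, on which all absolute values lie between $Z/A$ and $AZ$. Then, for $x$ running through the elements of the class in the cube,
$$\sum_xf_n(x\fb^{-1})=\frac{1+O(y^{-\eta})}{\rho_M(s)}\sum_xG_n\big(\log|Nx|-m\log Z\big),$$
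where $\rho_M(s)=\mathrm{Res}_1\zeta_{K_s}\cdot\prod_{\fp\mid M}(1-N\fp^{-1})$.
\end{prop}
\begin{proof}
Fix $A_1\ge1$. We first show that, with $O(T^{3/4})$ exceptions, every unitary Hecke character $\chi$ of $K_s$ of analytic conductor at most $T^{A_1}$ satisfies
\begin{equation}\label{primesum}
\sum_{P\in\cP_s}\omega_P\chi(P)=
\begin{cases}y^{i\tau}\dfrac{\sin\tau}{\tau}+O(y^{-\eta})&\text{if }\chi=N^{i\tau},\\[2mm] O(y^{-\eta})&\text{otherwise.}\end{cases}
\end{equation}
The set $\cP_s$ omits only $O(1)$ of the degree one primes in its range. So, if $\chi$ is $N^{i\tau}$ times a character of finite order, (\ref{primesum}) follows from Theorem~\ref{qrh} by the explicit formula \cite[Chapter 5]{IK}. Call the remaining characters generic.

By Weil's theorem, for large $q$ each cycle type of Frobenius occurs for a positive proportion of the residues $s\bmod q$. A proper subgroup misses some conjugacy class. Hence, by the large sieve, the fibre has the full symmetric group as Galois group for all but $O(T^{1/2}\log T)$ values of $s$. For the same reason, each Galois closure arises from $O(T^{1/2}\log T)$ values.

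Take $I$ such fields $E_1,\dots,E_I$ with distinct Galois closures, each having a generic character $\chi_i$ whose sum has modulus at least $y^{-\eta}$. It suffices to prove that $I\ll T^{1/5}$. For $i\ne i'$ the joint Galois group contains the product of the two alternating groups, so $E_i\otimes E_{i'}$ is a field. The character $(\chi_i\circ N)(\overline\chi_{i'}\circ N)$ of this field is not a power of the norm. Indeed, write the differentials of $\chi_i$ and $\chi_{i'}$ at infinity as $\sum c_\sigma\sigma$ and $\sum c'_{\sigma'}\sigma'$, summed over the complex embeddings. If all the differences $c_\sigma-c'_{\sigma'}$ were equal, then $c_\sigma$ would be constant and $\chi_i$ would not be generic.

Let $b_i$ be the completely multiplicative function with $b_i(q)=\sum_{NP=q}\chi_i(P)$ for unramified $q>m^4$, and $b_i(q)=0$ for other $q$. On $\mathrm{Re}\,z\ge3/4$, the Dirichlet series of $b_i\overline b_{i'}$ is an entire Hecke $L$-function times an Euler product bounded by $T^{o(1)}$. The convexity bound gives
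$$\sum_r\exp(-r/X)\,b_i(r)\overline{b_{i'}(r)}\ll X^{3/4}T^{A_2}\qquad(i\ne i'),$$
where $A_2$ depends only on $A_1$ and the curve. For $i=i'$ the sum is at most $X^{1+o(1)}$. Choose an integer $\nu$ with $T^{8A_2}\le X=y^\nu\le T^{8A_2+1}$. Then $(\sum_q\omega_qb_i(q))^\nu=\sum_{r\asymp X}c(r)b_i(r)$, where $c$ does not depend on $i$ and $\sum c(r)^2\le X^{-1+o(1)}$. The duality principle of the large sieve gives
$$IX^{-2\eta}\ll X^{o(1)}(1+IX^{-1/8}).$$
So $I\ll T^{1/5}$ for small $\eta$, and (\ref{primesum}) is proved.

Now bound the indicator function of the cube from above and below by functions which are smooth at the scale $ZT^{-A-1}$. Expand the sum over $x$ in characters of the id\`ele class group of modulus $M$. The character $\chi$ contributes its Fourier coefficient times the $n$-th power of (\ref{primesum}), with the $O(1)$ primes dividing $M$ removed. Up to twists by $N^{i\tau}$, at most $(TY)^{O(1)}$ characters have infinity type bounded by $Y$. The Fourier coefficients decay rapidly beyond $Y=T^{A+2}$, and we choose $A_1$ accordingly.

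The characters that are not powers of the norm, together with the $N^{i\tau}$ for $|\tau|>y^{\eta/2}$, give a relative error $T^{O(1)}y^{-\eta n/2}$. The exponent $O(1)$ does not depend on $n$, so this is negligible for large $n$. The remaining characters give the density $G_n$, whose Fourier transform is $(\sin\tau/\tau)^n$. The factor $\rho_M(s)$ comes from the class number formula, being the density of the ideals prime to $M$.
\end{proof}

\subsection{Logarithms at the infinite place}

Fix distinct real numbers $\sigma_i\ne0,1$ which are not branch points, indexed by $I=I_0\sqcup I_1$ with $|I_0|=|I_1|=me+2$. A \emph{slice} is either $L_\R$, or a coset of $L'_\R$ whose members do not vanish over $0$ and $1$.

For $h$ in a slice, let $\cD_h\subset\R^I$ be spanned by the indicator functions of $I_0$ and $I_1$ and by the vectors $(\log|\tau-\sigma_i|)_i$, where $\tau$ runs through the roots of $Nh$. Let $\mathcal B_i$ be the space of functions of $h$ spanned by $1$ and the $\log|h(x)|$ with $t(x)=\sigma_i$. Call $(b_i)\in\bigoplus\mathcal B_i$ \emph{trivial} if
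$$b_i=\alpha_\epsilon+\beta\log|Nh(\sigma_i)|\qquad(i\in I_\epsilon)$$
for some constants $\alpha_0,\alpha_1,\beta$. A trivial element takes its value at $h$ in $\cD_h$.

\begin{lem}\label{arch}
Every slice contains a closed ball with the following properties.

(i). For $h$ in the ball, $Nh$ has $me$ distinct roots, none equal to any $\sigma_i$. The vectors $1$ and $(\log|\tau-\sigma_i|)_i$, with $\tau$ taken up to conjugation, are linearly independent on $I_0$ and on $I_1$.

(ii). If $(b_i(h))_i\in\cD_h$ for all $h$ in an open subset of the ball, then $(b_i)$ is trivial.
\end{lem}
\begin{proof}
Complexify the slice and number the zeros $z_r$ of $h$ near a general real point. Put $\xi_{ri}=\log(t(z_r)-\sigma_i)$ and $\zeta_x=\log h(x)$. The real logarithms in the statement are affine combinations of these.

The variety $\{(h,z):h(z)=0\}$ is irreducible, so monodromy is transitive on the zeros. Hence, for every $r$ and every $x$ over $\sigma_i$, there is a loop around the hyperplane $h(x)=0$ which adds $2\pi\sqrt{-1}$ to $\xi_{ri}$ and to $\zeta_x$ and changes nothing else. A polynomial identity among the logarithms therefore persists under all substitutions
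$$\xi_{ri}\mapsto\xi_{ri}+\sum_{t(x)=\sigma_i}n_{rx},\qquad \zeta_x\mapsto\zeta_x+\sum_rn_{rx}\qquad(n_{rx}\in\mathbb C).$$
In particular the $\xi_{ri}$ are algebraically independent, which gives (i) on a small ball.

For (ii), restrict to one set $I_\epsilon$ and write $b_i=\alpha_i+\sum\beta_x\log|h(x)|$ with $\beta_{\bar x}=\beta_x$. The hypothesis is the vanishing of certain minors, so it persists as well. For $x,x'$ over $\sigma_i$, the substitution $n_{rx}=1$, $n_{rx'}=-1$ changes only $b_i$, by $\beta_x-\beta_{x'}$. A generic span contains no coordinate vector, so $\beta_x=\beta_i$ depends only on $i$.

Next make the columns $i$ and $i'$ of $(\xi_{ri})$ equal, and otherwise generic. Every vector in the span then has equal coordinates at $i$ and $i'$. Since $\log|Nh(\sigma_i)|=\log|Nh(\sigma_{i'})|$ can take any value, we get $\beta_i=\beta_{i'}$ and $\alpha_i=\alpha_{i'}$. Finally, by (i) the coefficients of the logarithms are determined on each $I_\epsilon$. So $\beta$ is the same on both.
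\end{proof}

Equip such a ball with a smooth compactly supported probability density. Let $\mathrm{pr}$ be the pointwise orthogonal projection onto $\cD_h$. As $\bigoplus\mathcal B_i$ is finite-dimensional, there is $c_0>0$ such that, in the $L^2$ norm,
\begin{equation}\label{gap}
\|\mathrm{pr}\,b\|\le(1-c_0)\|b\|\quad\text{if $b$ is orthogonal to the trivial elements.}
\end{equation}
The same holds on nearby slices with the translated density. For a compact set of slices we can therefore choose the densities and all constants uniformly.

\subsection{Families, samples and weights}\label{sec:weights}

Fix $0<\kappa\le1/60$ and integers $j,n$ with $\kappa<(j+40me)/n<2\kappa$, where $n$ is large in terms of $\kappa$ and the preceding data. Let $p$ be a prime tending to infinity. Choose primes $T_0\asymp p^{40}$ and $T_1\asymp T_0p^{1/me}$, and put
$$H=p^{j/m},\qquad y=(H^mT_0^{me})^{1/n},\qquad R=\lceil y^{10}\rceil,\qquad \Pi=\prod_{q\le\log\log p}q .$$
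Thus $p^\kappa\le y\le p^{2\kappa}$. Terms written $o(1)$, $y^{o(1)}$ or $O(y^{-\eta})$ may depend on $n$. The constants in $O(n^{-a})$ do not.

\begin{defn}
A \emph{family} $\cH\subset L$ is a set of one of the following two kinds.

(i). A coset of $\Pi pL$ whose members are congruent to $1$ modulo $\Pi$.

(ii). A coset of $\Pi pL'$ whose members restrict to $u_0\in\mathcal O_0$ and $u_1\in\mathcal O_1$. Here $u_0,u_1$ have divisors $jQ_0,jQ_1$ with $Q_0,Q_1\in\X(\F_p)$, and $(u_0,u_1)/H$ lies in a fixed compact set of invertible elements.
\end{defn}

We write $\E$ for the mean over $h\in\cH$, weighted by the chosen density at $h/H$. For a finite set $\fe\subset\cP$, we write $\E_\fe$ for the mean conditioned on the vanishing of $h$ at the points of $\fe$.

The members of $\cH$ have a common reduction $\bar h$ modulo $p$. A \emph{marked point} is a zero $Q\in\X(\F_p)$ of $\bar h$ such that $t$ is \'etale at $Q$ and $t(Q)$ is a simple root of $N\bar h$. For the second kind we require in addition that $Q\in\{Q_0,Q_1\}$.

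A \emph{sample} for $(\cH,Q)$ is a set $S=\bigcup_{i\in I}S_i$ of rational numbers with the following properties.
\begin{itemize}
\item For $i\in I_\epsilon$, the set $S_i$ consists of $R$ numbers $a/T_\epsilon$ within $T_0^{-1/10}$ of $\sigma_i$. Their numerators are multiples of $\Pi$ and form an arithmetic progression with difference $\Pi p^2$.
\item For $i\in I_0$, the residue $s\bmod p$ is not a root of $N\bar h$. We put $\fa_s=(1)$.
\item For $i\in I_1$, we have $s\equiv\tau+p\pmod{p^2}$, where $\tau\in[0,p)$ lifts $t(Q)$. We put $\fa_s=Q$.
\item Every $s\in S$ satisfies Proposition~\ref{good} for $n,\dots,n-3$, with $A$ a large constant independent of $n$.
\end{itemize}
Samples exist, because each window contains more than $T_0^{4/5}$ disjoint progressions of the required kind. At the primes dividing $\Pi$, the element $h_s$ is a unit. At the primes above $p$, it generates $\fa_s$ with probability $1-O(1/p)$. For the second kind this uses that $j\ge2$ and that $Q$ is a simple zero of $\bar h$.

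Let $\delta_M(s)$ be the probability, in the profinite completion of $\cH$, that $h_s$ generates $\fa_s$ at all primes dividing $M$. The number
$$c_s=\frac{\rho_M(s)}{\delta_M(s)\,G_n(0)}$$
does not depend on $M$ once $M$ is divisible by $\Pi pa(a-T_\epsilon)$ and by the index of $\mathcal O_s$. For $s\in S_i$ and a product $\fb$ of $r\le3$ points of $\cP_s$, put
$$w_s^\fb(h)=c_sf_{n-r}(h_s\fa_s^{-1}\fb^{-1}),\qquad
\Gamma_i^\fb(h)=\frac{G_{n-r}\big(\Theta_i(h)-\sum_{P\mid\fb}\theta_P\big)}{G_n(0)},$$
where
$$\Theta_i(h)=\log|T_\epsilon^{me}Nh(\sigma_i)|-\log N\fa_s-n\log y .$$
We omit $\fb$ when $r=0$. The function $\Theta_i$ is bounded independently of $n$ and $p$. The standard upper bound for the residue of $\zeta_{K_s}$ gives
\begin{equation}\label{sup}
0\le w_s^\fb\le y^{o(1)} .
\end{equation}
Let $v_P$ denote the valuation of $h_s$ at $P$. By the definition of $f_n$,
\begin{equation}\label{extract}
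w_sv_P=n\,q_P\omega_P\,w_s^P,\qquad w_s^P\,(v_{P'}-1_{P'=P})=(n-1)\,q_{P'}\omega_{P'}\,w_s^{PP'} .
\end{equation}
Expanding $\cos x\tau$ in the Fourier integral for $G_{n-r}$ gives, for bounded $x$,
\begin{equation}\label{taylor}
G_{n-r}(x)/G_n(0)=1+(\alpha+\beta x^2)/n+O(n^{-2}),
\end{equation}
where $\alpha,\beta$ are bounded constants depending on $n$ and $r$.

\begin{prop}\label{corr}
Let $s_1,\dots,s_r\in S$ be distinct, with $r\le3$ and $s_\nu\in S_{i_\nu}$. Let $\fe\subset\cP$ have at most three points, and let $\fb_\nu$ be the product of those lying on $D_{s_\nu}$. If $\psi$ is a function of $h/H$ with bounded Lipschitz norm, then
$$\E_\fe\Big[\psi\prod_\nu w_{s_\nu}^{\fb_\nu}\Big]=\fS(s_1,\dots,s_r)\,\E\Big[\psi\prod_\nu\Gamma_{i_\nu}^{\fb_\nu}\Big]+O(y^{-\eta}).$$
Here $\fS(s)=1$,
$$\fS(s,s')=\prod_{q<\sqrt y,\ q\nmid\Pi,\ s\equiv s'\ (q)}\delta_q(s)^{-1},$$
and $1\le\fS(s,s',s'')\le\fS(s,s')\fS(s,s'')\fS(s',s'')$.
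\end{prop}
\begin{proof}
The tuple $(h_{s_\nu})$ runs through a coset of a lattice of index $T_0^{O(1)}$ in the product of the maximal orders. Since $H$ is a large power of $T_0$, its distribution is given, up to a negligible error, by a density whose rescaled Lipschitz norm is $T_0^{O(1)}$. These exponents do not depend on $n$. Split the coset into classes modulo a suitable $M\le T_0^A$ and into products of small cubes, and apply Proposition~\ref{good} to each factor.

A class on which $h_{s_\nu}$ does not generate $\fa_{s_\nu}\fb_\nu$ has weight zero, unless the failure occurs at one of the $O(1)$ points of $\cP_{s_\nu}$ dividing $M$. By (\ref{sup}), such classes contribute $y^{-1+o(1)}$. The other classes give the stated formula, with $\fS$ equal to the product over $q\mid M$ of the joint local probability divided by $\prod_\nu\delta_q(s_\nu)$.

There are $O(1)$ primes $q\ge\sqrt y$ dividing $M$, and each contributes $1+O(1/q)$. For smaller $q$, the local events coincide when the $s_\nu$ are congruent modulo $q$, and they are independent otherwise. This gives the description of $\fS$.
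\end{proof}

The number $\delta_q(s)\ge1-m/q$ depends only on $s\bmod q$. So $\fS(s,s')$ is a sum, over squarefree $d$ with $s\equiv s'\pmod d$, of terms of size at most $O(1)^{\#\{q\mid d\}}/d$ that depend only on $s\bmod d$. The terms with $d>y$ contribute $y^{-1+o(1)}$.

Call \emph{subprogression} any subset of some $S_i$ defined by congruences modulo at most two distinct primes $q_P$. A subprogression is equidistributed modulo each remaining $d$. We obtain two facts.
\begin{itemize}
\item[(a)] The mean of $\fS(s,s')$ over the pairs $s\ne s'$ from two subprogressions does not depend on the subprogressions, up to $O(y^{-\eta})$.
\item[(b)] For fixed $s$, the mean of $\fS(s,s')^3$ over the $s'\ne s$ in a subprogression is $1+o(1)$. Indeed $\sum_{q\nmid\Pi}q^{-2}=o(1)$.
\end{itemize}

\section{Rigidity of reciprocity laws}\label{sec:rigid}

Fix a family $\cH$, a marked point $Q$ and a sample $S$. We consider only those $h$ for which $h/H$ lies in the chosen ball. The symbol $\av$ denotes an unweighted mean.

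\begin{defn}
A \emph{reciprocity law} is a collection of homomorphisms $\lambda_s:K_s^\times\to\R$ for $s\in S$ and $\lambda_h:K_h^\times\to\R$ for $h\in\cH$, such that for each $h$ the number
$$\lambda_s(h)-\lambda_h(t-s)$$
is the same for all $s$ with $w_s(h)\ne0$.
\end{defn}

A real homomorphism which is trivial on units extends uniquely to fractional ideals. This section proves the following result.

\begin{thm}\label{rigid}
There is a subset of $\cH$ of measure $1-o(1)$, whose members we call typical, such that every reciprocity law has the following properties.

(i). The $\lambda_s$, and the $\lambda_h$ with $h$ typical, are trivial on units.

(ii). For typical $h$, the value $\lambda_h(Q)$ is determined by $S$ and $(\lambda_s)_{s\in S}$. It depends neither on $h$ nor on $\cH$.
\end{thm}

We begin with the definition of typical sections. Let $\fb$ be a product of one or two points of $\cP\cap D_h$ over distinct primes. Put
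$$A_i^\fb(h)=\av_{s\in S_i,\ \fb\subset D_s}w_s^\fb(h),\qquad B_i(h)=\av_{s\in S_i}\frac{w_s(h)}{\Gamma_i(h)},\qquad \Delta_i^\fb=A_i^\fb-B_i\Gamma_i^\fb .$$
If $\fe$ consists of $\fb$ and at most one further point, lying over a different prime, then
\begin{equation}\label{variance}
\E_\fe|\Delta_i^\fb|^2\ll y^{-\eta}.
\end{equation}
To see this, remove from $A_i^\fb$ the $s$ for which $D_s$ contains the further point, and from $B_i$ those for which $D_s$ meets $\fe$. By (\ref{sup}) this costs $y^{-1+o(1)}$. Then expand the square. The diagonal is negligible, and by Proposition~\ref{corr} and (a) the three remaining means have the same main term.

Fix a small $\eta$ for which (\ref{variance}) holds, and put $\eta_0=\eta/4$. Call $P\in\cP\cap D_h$ \emph{regular} if $t(P)$ is a simple root of $Nh$ modulo $q_P$ and $|\Delta_i^P|\le y^{-\eta_0}$ for all $i$. Call $h$ \emph{typical} if it has at most $y^{1-\eta_0}$ irregular points and if, for all $i$,
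$$|B_i-1|\le\epsilon_p,\qquad \sum_{P,P'}\omega_P\omega_{P'}|\Delta_i^{PP'}|^2\le y^{-\eta_0}.$$
The sum is over the pairs of regular points above distinct primes, and $\epsilon_p$ tends to zero sufficiently slowly. We \emph{discard} the pair $(s,h)$ if $h$ is not typical or if $D_s$ contains an irregular point of $h$.

\begin{lem}\label{discard}
The typical sections have measure $1-o(1)$. Uniformly for $s\in S$ and $P\in\cP_s$,
$$\E[w_s1_{\rm discarded}]=o(1),\qquad \E_P[w_s^P1_{\rm discarded}]=o(1).$$
\end{lem}
\begin{proof}
Suppose that $h$ vanishes at $P'$. A multiple root at $t(P')$ requires one of boundedly many further linear conditions, so it has probability $O(1/y)$. With (\ref{variance}), it follows that $P'$ is irregular with probability $O(y^{-2\eta_0})$. This remains true if we also condition on a point $P$ over another prime.

We have $\sum_{P'\in\cP}q_{P'}^{-1}\ll y$, $\sum_{P'\in\cP}\omega_{P'}q_{P'}^{-1}\ll1$ and $\sum_{P'\in\cP_s}q_{P'}^{-1}\ll1$. The terms above the prime $q_P$ are bounded trivially. By Markov's inequality, each reason for discarding other than $|B_i-1|>\epsilon_p$ has probability $O(y^{-\eta_0})$, under $\E$ and under $\E_P$. By (\ref{sup}) these reasons contribute $o(1)$.

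Finally, Proposition~\ref{corr}, (b) and H\"older's inequality show that $\E[(B_i-1)^2]$, $\E[w_s(B_i-1)^2]$ and $\E_P[w_s^P(B_i-1)^2]$ are all $o(1)$.
\end{proof}

We now consider two kinds of functions of $(s,h)$:
$$\Lambda=\sum_{P}v_P\,\lambda(s,P)+b_s(h),\qquad \Phi=\sum_{P\text{ regular}}v_P\,\mu(h,P)+d_h(s).$$
Here $b_s$ is a combination of $1$ and the $\log|h(x)/H|$ with $t(x)=s$. The function $d_h$ is a combination of the indicator functions of the two halves of $S$ and of the $\log|\tau-s|$ with $Nh(\tau)=0$. We take $\Phi=0$ when $h$ is not typical.

For $s\in S_i$, replacing $s$ by $\sigma_i$ in the logarithms changes $b_s$ and $d_h$ by a relative error $o(1)$. In this way we regard $d_h$ as an element of $\cD_h$, and we define $\bar b_i\in\mathcal B_i$ as the mean of the $b_s$ over $S_i$. Put
$$\|\lambda_s\|^2=\sum_P\omega_P\lambda(s,P)^2,\qquad \cN^2=\av_s\big(n\|\lambda_s\|^2+\E[b_s^2]\big),$$
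$$\|\mu_h\|^2=\sum_P\omega_P\mu(h,P)^2,\qquad \cN'^2=\E\big[n\|\mu_h\|^2+\av_sd_h(s)^2\big].$$
The data are \emph{normalized} if
\begin{itemize}
\item each $\lambda(s,\cdot)$ and each $\mu(h,\cdot)$ is orthogonal to $1$ and to $\theta$ for the weights $\omega$;
\item $\sum_{s:\,P\in D_s}\lambda(s,P)=0$ for every $P$;
\item $\bar b=(\bar b_i)$ is orthogonal to the trivial elements.
\end{itemize}
Write $\langle F,F'\rangle=\E[\av_sw_sFF']$. Let $\epsilon_*$ stand for any quantity of size $O(n^{-1/2})+o(1)$.

\begin{lem}\label{gram}
For normalized data, $\langle\Lambda,\Lambda\rangle=(1+\epsilon_*)\cN^2$ and $\langle\Phi,\Phi\rangle=(1+\epsilon_*)\cN'^2$. The discarded pairs contribute $o(\cN^2)$ and $o(\cN'^2)$ respectively.
\end{lem}
\begin{proof}
Fix $s\in S_i$. By (\ref{extract}) and Proposition~\ref{corr}, $\E[w_s\Lambda^2]$ is the mean of
$$n\sum_P\omega_P\lambda(s,P)^2\Gamma_i^P+n(n-1)\sum_{P,P'}\omega_P\omega_{P'}\lambda(s,P)\lambda(s,P')\Gamma_i^{PP'}+2nb_s\sum_P\omega_P\lambda(s,P)\Gamma_i^P+b_s^2\Gamma_i,$$
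up to $o(\|\lambda_s\|^2+\E[b_s^2])$. The terms with $P^2\mid h_s$ are negligible by (\ref{sup}).

Now use (\ref{taylor}). Each monomial of degree at most two in $\theta_P,\theta_{P'}$ has degree at most one in one of the variables. By orthogonality, the second term is $O(n^{-1})\cdot n\|\lambda_s\|^2$. Likewise the third is $O(n^{-1})\cdot n\|\lambda_s\||b_s|$. This proves the first formula.

For a typical $h$, the same expansion holds for $\av_sw_s\Phi^2$, with $\mu,d_h$ in place of $\lambda,b_s$, with $A_i^\fb=B_i\Gamma_i^\fb+\Delta_i^\fb$ in place of $\Gamma_i^\fb$, and averaged over $i$. The terms with $\Delta$ are negligible by the definitions and the Cauchy--Schwarz inequality. Two regular points above the same prime do not lie on a common $D_s$. For regular $P$, the condition $P^2\mid h_s$ confines $s$ to one class modulo $q_P^2$. So pairs above one prime are negligible as well, and the second formula follows.

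On the support of $w_s$ we have $\Lambda^2\le(n+1)(\sum v_P\lambda(s,P)^2+b_s^2)$, and similarly for $\Phi$. The claim on discarded pairs for $\Lambda$ now follows from (\ref{extract}) and Lemma~\ref{discard}. For typical $h$, the discarded $s$ form a proportion $O(y^{-\eta_0})$ of $S$, and also of the $s$ for which $D_s$ contains a given regular point. With (\ref{sup}) this gives the claim for $\Phi$.
\end{proof}

\begin{lem}\label{cross}
For normalized data, $|\langle\Lambda,\Phi\rangle|\le(1-c_0+\epsilon_*)\cN\cN'$.
\end{lem}
\begin{proof}
For $s\in S_i$ and $P\in\cP_s$, formula (\ref{extract}) gives
$$X_s^P:=w_s^P\Lambda=w_s^P\big(\lambda(s,P)+b_s\big)+(n-1)\sum_{P'}q_{P'}\omega_{P'}\lambda(s,P')\,w_s^{PP'}.$$
We compare this with the smooth function
$$M_s^P=\Gamma_i^P\big(\lambda(s,P)+b_s\big)+(n-1)\sum_{P'}\omega_{P'}\lambda(s,P')\,\Gamma_i^{PP'}.$$
Write $\av_{s\ni P}$ for the mean over the $s\in S$ with $P\in D_s$. We claim that
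\begin{equation}\label{model}
\sum_{P\in\cP}\frac{\omega_P}{q_P}\,\E_P\Big|\av_{s\ni P}(X_s^P-M_s^P)\Big|^2=o(\cN^2).
\end{equation}

Put $\nu_s^2=\lambda(s,P)^2+\|\lambda_s\|^2+\E[b_s^2]$. Then $\sum_P\omega_Pq_P^{-1}\av_{s\ni P}\nu_s^2\ll\cN^2$. By (\ref{sup}), $\E_P|X_s^P|^2\le y^{o(1)}\nu_s^2$, so the diagonal in the expansion of (\ref{model}) is negligible.

Consider a pair $s\ne s'$. Remove from $X_s^P$ and $X_{s'}^P$ the $O(1)$ terms with $P'\in D_s\cap D_{s'}$. The part removed from $X_s^P$ has mean square at most $y^{-1+o(1)}\sum\lambda(s,P')^2$, summed over those $P'$. A given $P'\in\cP_s$ is removed only for a proportion $y^{-1+o(1)}$ of the pairs $(P,s')$. Hence the removal costs $O(y^{-\eta})\cN^2$ in total. Proposition~\ref{corr} applies to the remaining terms. It shows that the pair contributes at most a constant times $(\fS(s,s')-1+y^{-\eta})\nu_s\nu_{s'}$. Now (b) and the Cauchy--Schwarz inequality prove (\ref{model}).

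By (\ref{taylor}) and orthogonality,
$$M_s^P=\lambda(s,P)+b_s^*(h)+O(n^{-1})\,\nu_s,$$
where $b_s^*-b_s$ is a bounded multiple of $\sum\omega_{P'}\lambda(s,P')\theta_{P'}^2$. In particular $b_s^*$ does not depend on $P$. The first term has mean zero over $s\ni P$. For the second, the large sieve on the progressions $S_i$ gives
$$\sum_P\frac{\omega_P}{q_P}\Big|\av_{s\ni P}b_s^*-\av_{s\in S}b_s^*\Big|^2\ll\frac{\log y}{y}\,\cN^2 .$$
Combining these facts, we get
$$n\sum_P\frac{\omega_P}{q_P}\,\E_P\Big|\av_{s\ni P}X_s^P-\av_{s\in S}b_s^*\Big|^2=\epsilon_*^2\,\cN^2 .$$
By (\ref{extract}), the part of $\langle\Lambda,\Phi\rangle$ involving $\mu$ is, up to a negligible error,
$$\E\Big[n\sum_P\omega_P\,\mu(h,P)\av_{s\ni P}X_s^P\Big].$$
Since $\mu(h,\cdot)$ is orthogonal to $1$, this is $\epsilon_*\cN\cN'$.

The argument for (\ref{model}), without the point $P$, shows that $\av_{s\in S_i}w_s\Lambda$ differs in $L^2$ by $o(\cN)$ from
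$$\av_{s\in S_i}\Big(n\sum_P\omega_P\lambda(s,P)\Gamma_i^P+b_s\Gamma_i\Big)=\bar b_i+\epsilon_*\cN .$$
So the part involving $d_h$ is $\E[\av_i\bar b_i(h)d_h(i)]+\epsilon_*\cN\cN'$. As $d_h\in\cD_h$, the lemma follows from (\ref{gap}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Dirichlet's unit theorem, $\lambda_s$ and $\lambda_h$ are combinations of valuations and archimedean logarithms. If $w_s(h)\ne0$, then $D_s$ meets $D_h$ only in $\fa_s$ and in $n$ points of $\cP$, counted with multiplicity. At $Q$ and at the regular points, both curves are \'etale over $\Z$. There the valuations of $h_s$ and of $t-s$ are both equal to the intersection multiplicity. The denominator of $t-s$ on $D_h$ depends only on the half of $S$ containing $s$. Thus the reciprocity law gives an identity $\Lambda=\Phi$ on the pairs of positive weight that are not discarded.

The following operations preserve such an identity.

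(1). Add a function $a(P)$ to both $\lambda(s,P)$ and $\mu(h,P)$.

(2). On one curve, add $c+c'\log q_P$ to $\lambda(s,P)$ or to $\mu(h,P)$, and subtract $nc+c'\log(|Nh_s|/N\fa_s)$ from $b_s$ or from $d_h$.

(3). Add $\alpha_\epsilon+\beta\log|Nh(s)|$ to all $b_s$ and all $d_h$.

Use (1) and (2) to minimize $\av_s\|\lambda_s\|^2$. This gives the required conditions on $\lambda$. Then normalize $\bar b$ by (3), and $\mu$ by (2). On the pairs that are not discarded, $\langle\Lambda,\Lambda\rangle=\langle\Phi,\Phi\rangle=\langle\Lambda,\Phi\rangle$. For large $n$ and $p$, Lemmas~\ref{gram} and~\ref{cross} force $\cN=\cN'=0$.

So the original data arise from zero by the operations (1)--(3). On each curve the archimedean coefficients are therefore all equal, by the linear independence of the logarithms. This proves (i).

By the product formula we may now represent $\lambda_s$ and $\lambda_h$ without logarithms. We absorb $\beta\log q_P$ into $a(P)$. Then $\lambda_s(P)=a(P)+\gamma_s$, and $\lambda_h(P)=a(P)+\gamma_h$ at the regular points, for some constants $\gamma_s,\gamma_h$. Moreover
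$$\alpha_\epsilon'=n\gamma_s+\lambda_s(\fa_s)-e\lambda_s(T_\epsilon)$$
depends only on the half $\epsilon$ containing $s$. A typical $h$ has undiscarded pairs of positive weight in both halves. Comparing them gives
\begin{equation}\label{value}
\lambda_h(Q)-\lambda_h(T_1/T_0)=\alpha'_1-\alpha'_0 .
\end{equation}
The right side is determined by the $\lambda_s$, since $\gamma_s-\gamma_{s'}=\lambda_s(P)-\lambda_{s'}(P)$ at any common point $P\in\cP$.

To remove the rational constant in (\ref{value}) we use the convention, in force from now on, that $t-s$ in the definition of a reciprocity law stands for the primitive form $T_\epsilon t-a$. The argument above is unaffected, because this changes $d_h$ by a function that is constant on each half of $S$. The term $\lambda_h(T_1/T_0)$ is then absent from (\ref{value}), which proves (ii).
\end{proof}

We write $F_s=T_\epsilon t-a$ for this primitive form. Thus Theorem~\ref{rigid} concerns collections for which $\lambda_s(h)-\lambda_h(F_s)$ is independent of $s$.

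\section{Quantitative torsion theorem}\label{sec:torsion}

\subsection{The statement}

Let $K$ be a number field over which $x_0$, $x_1$ and all endomorphisms of $J_{\overline\Q}$ are defined. The points $x_0,x_1$ embed $K_0$ and $K_1$ in $K$. Let $N_0$ be an integer divisible by the indices of the orders $\mathcal O_0$ and $\mathcal O_1$. Fix finitely many generators of the group of units of $K$ congruent to $1$ modulo $N_0$, and call them the basic units.

Call $\pi\in\mathcal O_K$ \emph{balanced} if $\pi\equiv1\pmod{N_0}$ and the ratios of its archimedean absolute values are bounded by a fixed constant. We take this constant so large that every ideal which is trivial in the ray class group modulo $N_0$ has a balanced generator whose products with the basic units are also balanced.

\begin{thm}\label{torsion}
For every $\varepsilon>0$ there is a multiple $j\ge2$ of the ray class number with the following property. Let $\fp$ be a degree one prime of $K$ of sufficiently large norm $p$, let $\pi$ be a balanced generator of $\fp^j$, and put $u_i=N_{K/K_i}\pi$. Then there are an integer
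$$1\le D\le\exp(p^\varepsilon)$$
and an element $z\in K_2(\Q(C))$ whose tame symbol is $u_0^D$ at the fibre over $0$, is $u_1^{-D}$ at the fibre over $1$, and is trivial elsewhere.

Moreover, $z$ is a sum of symbols $\{\varphi,h\}$ such that, over the primes in $\Sigma$, the divisors of $\varphi$ and $h$ on $\X$ are horizontal and disjoint.
\end{thm}

\subsection{The case of a closed fibre}

\begin{lem}\label{chain}
Let $p$ be large, and let $Q_0,Q_1\in\X(\F_p)$ lie over finite values of $t$ which are not branch points. There is a set of $O(\log p)$ sections $\bar h\in L/pL$ with the following properties.

(i). Each $N\bar h$ has $me$ distinct roots in $\F_p$, none of which is a branch point.

(ii). Each of $Q_0,Q_1$ is a zero of one of the sections.

(iii). If $a$ is a real function on their zeros such that $\sum_{\bar h(Q)=0}a(Q)$ does not depend on $\bar h$, then $a(Q_0)=a(Q_1)$.
\end{lem}
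\begin{proof}
Call a divisor split if it is a sum of rational points over distinct finite values of $t$ which are not branch points. By Weil's bound for characters of $J(\F_p)$, a divisor class of degree $b\ge2g+1$ is the sum of $(1+o(1))p^{b-g}$ ordered $b$-tuples of rational points. Applying this to $b$, $b-1$ and $b-2$, we see that every class of degree $b\ge2g+3$ contains a split divisor avoiding any given bounded set of values of $t$.

Take $b=me/3$, and identify the classes of degree $b$ with $J(\F_p)$ by means of $\mathcal O(e/3)$. Three split divisors with disjoint sets of values, whose classes sum to zero, form the zero divisor of a section satisfying (i). Subtract a constant from $a$ so that the common sum in (iii) is zero.

Two equivalent split divisors can be completed by the same pair. So, at the cost of two sections, they have the same value under $a$. We denote it by $\bar a(\xi)$, where $\xi$ is their class. In the same way, each instance of $\bar a(\xi+\xi')=\bar a(\xi)+\bar a(\xi')$ follows from $O(1)$ sections. By repeated doubling and addition, $O(\log p)$ sections give $\#J(\F_p)\cdot\bar a(\xi)=0$ for a given $\xi$. Apply this to two split divisors $Q_0+E$ and $Q_1+E$.
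\end{proof}

\subsection{Proof of the statement}

Take $\kappa=\min(\varepsilon,1)/60$, and choose $n$ and $j$ as in Section~\ref{sec:weights}. The element $u_i$ lies in $\mathcal O_i$ and has divisor $jQ_i$, where $Q_i$ is the reduction of $x_i$ at $\fp$. Its absolute values are comparable with $H$, by constants independent of $j$. So there is a family $\cH_*$ of the second kind, with values $u_0,u_1$, for which both $Q_0$ and $Q_1$ are marked points.

For each section in Lemma~\ref{chain}, take the family of the first kind with that reduction. All its zeros are marked points. Altogether we have $O(\log p)$ families and marked points. For each marked point $Q$, choose one sample that serves for all the families in which $Q$ is marked.

For $h$ in these families, consider the symbols
\begin{equation}\label{symbols}
\{F_s/F_{s'},h\},\qquad \{p,h\},\qquad \{t/(t-1),h\}.
\end{equation}
In the first, $s$ and $s'$ lie in one sample for the family of $h$, and $w_s(h)w_{s'}(h)\ne0$. The third is used only for $h\in\cH_*$. All these symbols satisfy the condition over $\Sigma$. We record their tame symbols in
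$$\mathbf M\oplus\bigoplus_hK_h^\times,\qquad \mathbf M=K_0^\times\oplus K_1^\times\oplus K_\infty^\times\oplus\bigoplus_sK_s^\times .$$

We claim that $(u_0,u_1^{-1})$ lies in their rational span. Let $\lambda$ be a real homomorphism on this group which kills them. The first symbols in (\ref{symbols}) say that $\lambda$ is a reciprocity law for each family and each of its samples. By Theorem~\ref{rigid}, there are numbers $a(Q)$ with $\lambda_h(Q)=a(Q)$ for typical $h$.

A family has at most $me$ marked points, so it contains an $h$ that is typical for all of them. For the first kind, the symbol $\{p,h\}$ gives
$$\sum_{\bar h(Q)=0}a(Q)=\lambda_h(p)=e\lambda_\infty(p).$$
Hence $a(Q_0)=a(Q_1)$ by Lemma~\ref{chain}. For $h\in\cH_*$, the function $t/(t-1)$ has divisor $jQ_0-jQ_1$ on $D_h$. The third symbol therefore gives
$$\lambda_0(u_0)-\lambda_1(u_1)=j\big(a(Q_0)-a(Q_1)\big)=0,$$
which proves the claim.

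It remains to bound the denominator. We use the following consequence of the box principle. Suppose that a free abelian group has a norm which is at least $c>0$ on non-zero elements. Then the relations among $r$ elements of norm at most $B\ge c$ are spanned over $\Q$ by integral relations with coefficients at most $(3rB/c)^r$. Indeed, it suffices to treat a minimal dependent set. Its $(N+1)^r$ combinations with coefficients in $[0,N]$ take at most $(3rNB/c)^{r-1}$ values.

We apply this to our groups modulo torsion, with the sum of the logarithmic heights as norm. All the fields have bounded degree, so $c$ and the exponent of the torsion are uniform. For a given $h$, the symbols (\ref{symbols}) are generated by at most $y^{11}$ of them, and their tame symbols have norm $O(\log p)$. So the combinations with trivial component in $K_h^\times$ are spanned over $\Q$ by combinations with coefficients at most $\exp(y^{12})$.

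As $h$ varies, the tame symbols of these combinations lie in a subgroup of $\mathbf M$ of rank at most $y^{13}$. Indeed, their components in $K_s^\times$ are units outside $\cP_s$ and the primes dividing $pT_0T_1$. By the claim, $(u_0,u_1^{-1})$ lies in the rational span of at most $y^{13}$ independent elements among them. A second application of the box principle gives an integral relation with $D\le\exp(y^{27})\le\exp(p^\varepsilon)$. This proves Theorem~\ref{torsion}. \qed

\section{Selmer groups}\label{sec:selmer}

\subsection{A reciprocity law for Selmer classes}

Put $V=H^1(\overline C,\Q_\ell)$ and $W=H^1(\overline C,\QZ)=\mathrm{Hom}(T_\ell J,\QZ)$. A class in $H^1(C_{\Q_v},\Z_\ell)$ is \emph{split} if it restricts to zero at every closed point.

\begin{lem}\label{local}
The image of $H^1_f(\Q_v,V)$ in $H^1(\Q_v,W)$ is zero for $v\notin\Sigma$. For $v\in\Sigma$, it is generated by the classes $\chi\cup\gamma$, where $\chi\in H^1(\Q_v,\QZ)$ is unramified and $\gamma$ is split.
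\end{lem}
\begin{proof}
For $v=\infty$ this is clear. For finite $v$, the space $H^1_f(\Q_v,V)$ is the cokernel of $1-\mathrm{Frob}$ on the inertia invariants, or on $D_{\rm cris}(V)$ if $v=\ell$. In the second case we use that $\mathrm{Fil}^0D_{\rm dR}(V)=D_{\rm dR}(V)$. The eigenvalue $1$ occurs only in the part of weight zero. Frobenius has finite order on that part, and it vanishes for good reduction. So $H^1_f(\Q_v,V)$ consists of the unramified classes with values in $H^0(\Q_v,V)$. The latter space is spanned by split classes, by Saito's class field theory \cite{Sa}.
\end{proof}

Over $K$, the relative cohomology $\widetilde W=H^1(\overline C,\{x_0,x_1\};\QZ)$ is an extension
$$0\to\QZ\to\widetilde W\to W\to0,$$
whose class is, up to sign, the Kummer class of $\delta$.

Fix $\varepsilon>0$. Call $\fp$ a \emph{test prime} if Theorem~\ref{torsion} applies to it. For each test prime choose a balanced generator $\pi$ of $\fp^j$, and let $D(\fp)$ be $2j$ times the integer $D$ given by the theorem. These integers do not depend on $\ell$.

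\begin{prop}\label{lift}
There is an integer $D_0\ge1$, independent of $\ell$, such that every $c\in D_0\,\mathrm{Sel}_\ell(J)$ has, after restriction to $K$, a lift $\tilde c\in H^1(K,\widetilde W)$ with the following properties.

(i). The class $\tilde c$ is unramified outside $\Sigma$ and $\ell$.

(ii). For every test prime $\fp$, the restriction of $D(\fp)\tilde c$ to $K_\fp$ is zero.

(iii). If $\ell$ is large and $\ell c=0$, then $\ell\tilde c$ comes from a character of order $\ell^{O(1)}$.
\end{prop}
\begin{proof}
Let $Y\subset C$ be the union of the fibres over $0$ and $1$, and put $U=C\setminus Y$. By Tate's theorem, $H^2(E,\QZ)=0$ when $E$ is a number field or one of its completions. Also $H^3(\Q,\QZ)$ is killed by $2$. So twice any Selmer class comes from a geometrically trivial class in $H^2(C,\QZ)$, which lifts to a class $\hat c\in H^2_c(U,\QZ)$.

By Lemma~\ref{local}, at each place $v$ we can write
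$$\hat c_v=\partial a_v+\sum\chi\cup\tilde\gamma,\qquad a_v\in H^1(Y_{\Q_v},\QZ).$$
The sum occurs only for $v\in\Sigma$, and each $\tilde\gamma\in H^1_c(U_{\Q_v},\Z_\ell)$ lifts a split class.

By the localization sequence, the element $z$ of Theorem~\ref{torsion} lifts to $K_2(U)$. It therefore has a Chern class in $H^2(U,\Z_\ell(2))$. The cup product with $\hat c$, followed by the trace, lies in the Brauer group of $\Q$. So its local invariants have sum zero. The term $\partial a_v$ contributes, up to a fixed sign, the value of $a_v$ on the tame symbols of $z$.

We claim that the terms $\chi\cup\tilde\gamma$ contribute zero. Let $\{\varphi,h\}$ be one of the symbols in $z$, and take a regular proper model of $C_{\Q_v}$ dominating $\X$. By the condition over $\Sigma$, the tame symbol of $\{\varphi,h\}$ is a unit along each horizontal prime divisor, and it is a constant along each vertical one. Since $\chi$ is unramified, all residues of $\chi\cup\{\varphi,h\}\in H^3(\Q_v(C),\QZ(2))$ vanish. Such a class is zero by Kato's Hasse principle \cite[Proposition 5.2]{Ka1}. Hence $\chi\cup z$ is supported on closed points of $U_{\Q_v}$. There $\tilde\gamma$ vanishes, which proves the claim.

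Restricting $\hat c$ to $K$ and to the two points gives a class $\tilde c\in H^1(K,\widetilde W)$. For a place $\mathfrak q$ of $K$, let $b_{\mathfrak q}$ be the difference of the restrictions of $a_v$ along $x_0$ and $x_1$. Outside $\Sigma$, the local class $\tilde c_{\mathfrak q}$ is the image of $b_{\mathfrak q}$. So $b_{\mathfrak q}$ is unramified for almost all $\mathfrak q$. The compatibility of local reciprocity with norms now gives
\begin{equation}\label{rec}
D\sum_{\mathfrak q}b_{\mathfrak q}(\pi)=0 .
\end{equation}

Apply (\ref{rec}), for one fixed test prime, to a generator $\pi$ and to its products with the basic units. It follows that a fixed even multiple of $\sum b_{\mathfrak q}$ kills $\mathcal O_K^\times$. We multiply all the classes by this integer, which determines $D_0$. By class field theory, the restriction of $(b_{\mathfrak q})$ to the local units then extends to a global character with values in $\QZ$. Subtract this character from $\tilde c$ and from the $b_{\mathfrak q}$. Equation (\ref{rec}) is unchanged, and now every $b_{\mathfrak q}$ is unramified. This gives (i). Equation (\ref{rec}) becomes $D(\fp)\,b_\fp(\mathrm{Frob}_\fp)=0$, which gives (ii).

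For (iii), the class $\ell\tilde c$ comes from a global character $\psi$, unramified outside $\Sigma$ and $\ell$. Above $\Sigma$ it is unramified for large $\ell$. For $\mathfrak q\mid\ell$, the character $\psi_{\mathfrak q}-\ell b_{\mathfrak q}$ comes from $H^0(K_{\mathfrak q},W)$. For large $\ell$, Raynaud's theorem \cite{Ray} shows that a constant quotient of $J[\ell^r]$ over $K_{\mathfrak q}$ factors through the \'etale part. Thus $H^0(K_{\mathfrak q},W)$ has order at most $\#J(\F_{\mathfrak q})=\ell^{O(1)}$. As the class group of $K$ is finite, $\psi$ has order $\ell^{O(1)}$.
\end{proof}

\subsection{Proof of the main theorem}

By Shapiro's lemma we may replace $A$ by its Weil restriction to $\Q$. This is an isogeny factor of the Jacobian of a curve $C$ as in Section~\ref{sec:notation}. Selmer groups are cofinitely generated, so it suffices to treat $A=J$.

We use two known facts.
\begin{itemize}
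\item There is $e_0\ge1$ such that, for all $\ell$, the image of $G_K$ in $\mathrm{GL}(T_\ell J)$ contains the $e_0$-th powers of all homotheties (Serre, see \cite{Wi}).
\item Let $\varkappa$ be the Kummer cocycle of $\delta$. On the Galois group of the field generated by all torsion points of $J$, it has open image in $\prod_\ell T_\ell J$ (\cite{Ri}, \cite[Theorem 1]{Ber}). This uses our choice of $\delta$.
\end{itemize}

Write $\widetilde W=\QZ\oplus W$, with the action $\sigma(x,\phi)=(x+(\sigma\phi)(\varkappa(\sigma)),\sigma\phi)$. A cocycle $\tilde c=(c',c)$ satisfies
$$c'(\sigma\tau)=c'(\sigma)+c'(\tau)+(\sigma c(\tau))(\varkappa(\sigma)).$$
If $\sigma-1$ is invertible, the restriction of $\tilde c$ to the free procyclic group generated by $\sigma$ is trivial exactly when
$$Z(\sigma):=c'(\sigma)-\big(\sigma(\sigma-1)^{-1}c(\sigma)\big)(\varkappa(\sigma))=0 .$$
If $\sigma$ and $\tau$ act trivially on the module in which $c$ takes its values, then their commutator $\gamma$ satisfies
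\begin{equation}\label{comm}
Z(\gamma\sigma')-Z(\sigma')=c(\tau)(\varkappa(\sigma))-c(\sigma)(\varkappa(\tau))
\end{equation}
whenever $Z(\sigma')$ is defined. The same formulas hold with coefficients in $\Q_\ell$.

Suppose that $c$ is a non-zero class over $K$ with values in $V$, or in $W[\ell]$ for large $\ell$. Then the right side of (\ref{comm}) can be made non-zero. Indeed, take a homothety $\alpha$ in the Galois image with $\alpha^2\ne1$. It is central, so $c$ remains non-zero on the kernel of the action. Conjugation by $\alpha$ multiplies $\varkappa$ by $\alpha$ and $c$ by $\alpha^{-1}$. So on this kernel the span of the values of $(\varkappa,c)$ is the product of the two separate spans, and the span of $\varkappa$ is the whole space.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
The classes satisfying (i) and (ii) of Proposition~\ref{lift} form a cofinitely generated group. Its image contains the restriction to $K$ of $D_0\,\mathrm{Sel}_\ell(J)$. Suppose that $\mathrm{Sel}_\ell(J)$ is infinite. Passing to Tate modules gives a class $\tilde c=(c',c)$ with coefficients in $\Q_\ell$ such that $c\ne0$ and $\tilde c$ is trivial at every test prime. The test primes have density one. By Chebotarev's theorem and continuity, $Z$ vanishes wherever it is defined. This contradicts (\ref{comm}).
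\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $\ell\le x$ be a large prime with $\mathrm{Sel}_\ell(J)\ne0$. Take a class $c$ of order $\ell$. It remains non-zero over $K$, and it has a lift $\tilde c$ as in Proposition~\ref{lift}. By part (iii) of that proposition, $\tilde c$ is represented by a cocycle with values in a submodule $\ell^{-r}\Z/\Z\oplus W[\ell]$ of order $\ell^{O(1)}$.

The action and the cocycle factor through the Galois group of an extension $E/K$ of degree $\ell^{O(1)}$, unramified outside $\Sigma$ and $\ell$. The logarithm of the discriminant of $E$ is therefore $\ell^{O(1)}$.

In each coset of the homotheties, at most $2g$ elements have the eigenvalue $1$. So $Z$ is defined on a proportion $1-O(1/\ell)$ of $\mathrm{Gal}(E/K)$. By (\ref{comm}), it vanishes on a proportion at most $1/\ell$.

The proof of the effective Chebotarev theorem in \cite{LO}, with Theorem~\ref{qrh} in place of the Riemann hypothesis, gives an error term $\ell^{O(1)}X^{63/64}$ for the primes of norm at most $X$. Hence there is a constant $B$, independent of $\varepsilon$, with the following property. For $X=x^B$ and large $x$, the class $\tilde c$ is non-zero at more than half of the test primes of norm at most $X$. At each of these primes, $\ell$ divides $D(\fp)$.

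Each $D(\fp)$ has $O(X^\varepsilon)$ prime factors. Counting the pairs $(\ell,\fp)$ with $\ell\mid D(\fp)$, we find that there are $O(x^{B\varepsilon})$ such primes $\ell$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Byproduct: the dimension formula of Bloch and Kato}

\begin{cor}\label{rank}
For every abelian variety $A$ over a number field $k$ and every prime $\ell$,
$$H^1_f\big(k,H^1(\overline A,\Q_\ell)\big)=0,\qquad \dim H^1_f\big(k,H^1(\overline A,\Q_\ell(2))\big)=[k:\Q]\dim A .$$
\end{cor}
\begin{proof}
The first equality is Theorem~\ref{main}(i). Put $V'=H^1(\overline A,\Q_\ell(2))$. A polarization identifies $V'^\vee(1)$ with $H^1(\overline A,\Q_\ell)$, and neither representation has invariants. The Poitou--Tate formula \cite[Chapter II]{FP} gives
$$\dim H^1_f(k,V')-\dim H^1_f(k,V'^\vee(1))=\sum_{v\mid\ell}\dim_{\Q_\ell}D_{{\rm dR},v}(V')/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim H^0(k_v,V').$$
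The two sums are $2[k:\Q]\dim A$ and $[k:\Q]\dim A$.
\end{proof}

The number $[k:\Q]\dim A$ is the order of vanishing of $L(A,s)$ at $s=0$ predicted by the functional equation.

\section{Application: $K_2$ of arithmetic surfaces}\label{sec:app}

In this section $C$ is a smooth, projective, geometrically connected curve of genus $g$ over a number field $k$, and $\X$ is a regular proper flat model of $C$ over $\mathcal O_k$.

\begin{thm}\label{application}
Suppose that $K_2(\X)$ is finitely generated modulo torsion. Then its rank is at most $g[k:\Q]$. If moreover the image of the regulator in (\ref{khat}) spans $H^2_{\mathcal D}(\X,\R(2))$, then the regulator maps $K_2(\X)/\mathrm{torsion}$ isomorphically onto a lattice.
\end{thm}
\begin{proof}
Let $\mathbf K\subset K_2(k(C))$ be the kernel of the tame symbols along all prime divisors of $\X$. The coniveau spectral sequence shows that $K_2(\X)\to\mathbf K$ is surjective with torsion kernel. Here we use that $K_2$ of a global field and the higher K-groups of a finite field are torsion, and that $SK_1$ of a ring of integers vanishes. Choose $\xi_1,\dots,\xi_r\in K_2(\X)$ which give a basis of $\mathbf K$ modulo torsion.

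Let $\ell$ be a large prime. The classes of the $\xi_i$ lie in $H^1_f(k,H^1(\overline C,\Q_\ell(2)))$. At $v\nmid\ell$ this holds because $H^2(\X_{\mathcal O_v},\Q_\ell(2))=0$, by proper base change and weights. At $v\mid\ell$ it is a theorem of Nizio{\l} \cite{Ni}. By Corollary~\ref{rank}, it suffices to show that these classes are linearly independent over $\Q_\ell$.

Suppose that $\sum a_i\xi_i$ has class zero, with $a_i\in\Z_\ell$. Let $N$ be divisible by $\ell$ and by the primes of bad reduction. We have $H^2(\mathcal O_k[1/N],\Q_\ell(2))=0$ by \cite{Ga1} and \cite{Tat}. So the Leray spectral sequence shows that, after scaling the $a_i$, the class of $\sum a_i\xi_i$ in $H^2(\X[1/N],\Z_\ell(2))$ is zero.

By Suslin \cite{Su}, the group $H^0(C,\mathcal K_2)/\ell^\nu$ injects into $H^2(C,\Z/\ell^\nu(2))$ for every $\nu$. Hence $\sum a_i\xi_i$ vanishes in the $\ell$-adic completion of $H^0(C,\mathcal K_2)$. The quotient $H^0(C,\mathcal K_2)/\mathbf K$ embeds in a direct sum of multiplicative groups of global function fields, so its Tate module is zero. Therefore $\sum a_i\xi_i$ already vanishes in the completion of $\mathbf K$, and all the $a_i$ are zero.

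For the last assertion, at most $g[k:\Q]$ vectors that span a real vector space of this dimension form a basis of it.
\end{proof}

\begin{thebibliography}{Ber}

\bibitem[Be]{Be} Beilinson A. A., \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. \textbf{30}(1985), 2036-2070.

\bibitem[Ber]{Ber} Bertrand D., \emph{Galois representations and transcendental numbers}, in \emph{New advances in transcendence theory}, Cambridge Univ. Press, 1988, 37-55.

\bibitem[BK]{BK} Bloch S. and Kato K., \emph{$L$-functions and Tamagawa numbers of motives}, in \emph{The Grothendieck Festschrift, Vol. I}, Birkh\"auser, 1990, 333-400.

\bibitem[Bl]{Bl} Bloch S., \emph{Algebraic K-theory and classfield theory for arithmetic surfaces}, Ann. of Math. \textbf{114}(1981), 229-265.

\bibitem[CT]{CT} Cureton and Thorner, preprint, 2026, Theorem 1.1 and Corollary 1.2, as quoted in \cite{Li}.

\bibitem[DK]{DK} Duke W. and Kowalski E., \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. \textbf{139}(2000), 1-39.

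\bibitem[Fl1]{Fl1} Flach M., \emph{A generalisation of the Cassels-Tate pairing}, J. reine angew. Math. \textbf{412}(1990), 113-127.

\bibitem[Fl2]{Fl2} Flach M., \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. \textbf{109}(1992), 307-327.

\bibitem[FP]{FP} Fontaine J.-M. and Perrin-Riou B., \emph{Autour des conjectures de Bloch et Kato}, in \emph{Motives}, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994, 599-706.

\bibitem[Ga1]{Ga1} Garland H., \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. \textbf{94}(1971), 534-548.

\bibitem[Ga2]{Ga2} Garland H., \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97}(1973), 375-423.

\bibitem[IK]{IK} Iwaniec H. and Kowalski E., \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[Ja]{Ja} Jannsen U., \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, in \emph{Galois groups over $\Q$}, Springer, 1989, 315-360.

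\bibitem[Ka1]{Ka1} Kato K., \emph{A Hasse principle for two dimensional global fields}, J. reine angew. Math. \textbf{366}(1986), 142-183.

\bibitem[Ka2]{Ka2} Kato K., \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295}(2004), 117-290.

\bibitem[Ki]{Ki} Kings G., \emph{The Tamagawa number conjecture for CM elliptic curves}, Invent. Math. \textbf{143}(2001), 571-627.

\bibitem[Li]{Li} Liu B., \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[LL]{LL} Lenstra A. K. and Lenstra H. W. (eds.), \emph{The development of the number field sieve}, Lecture Notes in Math. \textbf{1554}, Springer, 1993.

\bibitem[LO]{LO} Lagarias J. C. and Odlyzko A. M., \emph{Effective versions of the Chebotarev density theorem}, in \emph{Algebraic number fields}, Academic Press, 1977, 409-464.

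\bibitem[Ni]{Ni} Nizio{\l} W., \emph{On the image of $p$-adic regulators}, Invent. Math. \textbf{127}(1997), 375-400.

\bibitem[OA]{OA} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.

\bibitem[Ra]{Ra} Raskind W., \emph{On $K_1$ of curves over global fields}, Math. Ann. \textbf{288}(1990), 179-193.

\bibitem[Ray]{Ray} Raynaud M., \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102}(1974), 241-280.

\bibitem[Ri]{Ri} Ribet K., \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. \textbf{46}(1979), 745-761.

\bibitem[Sa]{Sa} Saito S., \emph{Class field theory for curves over local fields}, J. Number Theory \textbf{21}(1985), 44-80.

\bibitem[Si]{Si} Silverman J. H., \emph{Heights and the specialization map for families of abelian varieties}, J. reine angew. Math. \textbf{342}(1983), 197-211.

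\bibitem[Su]{Su} Suslin A. A., \emph{Algebraic K-theory and the norm-residue homomorphism}, J. Soviet Math. \textbf{30}(1985), 2556-2611.

\bibitem[Tan]{Tan} Tang S., \emph{Localization theorem for higher arithmetic K-theory}, arXiv preprint, 2014.

\bibitem[Tat]{Tat} Tate J., \emph{Relations between $K_2$ and Galois cohomology}, Invent. Math. \textbf{36}(1976), 257-274.

\bibitem[Wi]{Wi} Wintenberger J.-P., \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. reine angew. Math. \textbf{553}(2002), 1-16.

\end{thebibliography}

\end{document}
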